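\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sn}{sn}

\begin{document}
\title[Pinched Four-Spheres]{A Differentiable Sphere Theorem for $5/31$-Pinched Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homotopy $S^4$ or $\mathbb{RP}^4$ with sectional curvatures in $[5/31,1]$ is diffeomorphic to the standard one.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we combine the Ricci flow classification of four-manifolds with positive isotropic curvature (\cite{Hamilton}, \cite{CTZ}, \cite{CZ}) with a volume estimate, in order to determine the smooth type of the spheres in the four-dimensional pinching theorems of \cite{Ville}, \cite{Seaman} and \cite{BKM}. It turns out that none of them is exotic.

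\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected Riemannian four-manifold with sectional curvatures in $[5/31,1]$. If the universal cover of $M$ is homeomorphic to $S^4$, then $M$ is diffeomorphic to $S^4$ or $\mathbb{RP}^4$.
\end{theorem}

A closed simply connected four-manifold with curvatures in $[\delta,1]$ is \emph{homeomorphic} to $S^4$ or $\mathbb{CP}^2$ when $\delta=4/19$ by Ville \cite{Ville}, and when $\delta\approx0.188$ by Seaman \cite{Seaman}. Bettiol, Kummer and Mendes \cite{BKM}, building on \cite{DR}, reached $\delta=1/(1+3\sqrt3)=0.16139\ldots$. The conclusion is expected to hold up to diffeomorphism. This was known for $\delta=1/4$ by Brendle and Schoen \cite{BS}, and for $\delta=1/4-\varepsilon$, with an ineffective $\varepsilon$, by Petersen and Tao \cite{PT}. As $5/31=0.16129\ldots$, Theorem \ref{main} settles the spherical case throughout the range of \cite{BKM}. By Synge's theorem the fundamental group has order at most two, and $\chi(\mathbb{CP}^2)$ is odd, so we obtain

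\begin{corollary}
A closed connected four-manifold with sectional curvatures in $[1/(1+3\sqrt3),1]$ is diffeomorphic to $S^4$ or $\mathbb{RP}^4$, or homeomorphic to $\mathbb{CP}^2$.
\end{corollary}

In particular the exotic projective spaces of \cite{CS} and \cite{FS} have no such metrics. We do not determine the smooth structure when $M$ is homeomorphic to $\mathbb{CP}^2$.

The closest earlier result is the recent theorem \cite[Corollary 5.4]{Vol} that a homotopy four-sphere with $\sec\geq1$ and volume at least $\pi^2/3$ is standard. Together with the volume bound of Klingenberg and G\"unther it covers only $\delta\geq1/\sqrt8$. To get below $1/4$ we keep track of the mean scalar curvature in both the upper and the lower bound for the volume. On an exotic manifold no conformal metric has positive isotropic curvature, as in Chen and Zhu \cite{CZ}. This forces the Gauss--Bonnet integrand to be large on average, so the volume is small. On the other hand, averaging the logarithm of the Jacobian of the exponential map over the geodesic flow shows that the volume is large. Such averaging goes back to Green \cite{Green} and Berger \cite{Berger}. The use of Thorpe's trick to control the Ricci term in the Gauss--Bonnet integrand is taken from \cite{BKM}.

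We refer to \cite{Petersen} for standard comparison geometry and to \cite{Besse} for four-dimensional curvature algebra.

\section{Proof of Theorem \protect\ref{main}}

Suppose that $M$ is diffeomorphic to neither $S^4$ nor $\mathbb{RP}^4$. Rescale so that
\[
1\leq\sec\leq\Lambda=1+\kappa,\qquad \kappa=5.2 .
\]
A bar denotes the average over $M$, or equivalently over its universal cover $\tilde M$. For a matrix $X$ we put $|X|^2=\tr X^tX$, and $x_+=\max\{x,0\}$. An orientation of a tangent space splits $\wedge^2=\wedge^+\oplus\wedge^-$, and the curvature operator $R$ takes the form
\[
R-\mathrm{Id}=\begin{pmatrix}A&B\\B^t&C\end{pmatrix},\qquad \tr A=\tr C=3v,\qquad v=\frac{\scal}{12}-1\in[0,\kappa].
\]
Let $P=|A|^2+|C|^2-2|B|^2$. Since $\chi(\tilde M)=2$, the Gauss--Bonnet formula reads
\begin{equation}\label{GB}
16\pi^2=(6+12\bar v+\bar P)\vol\tilde M .
\end{equation}
Set $\theta=3\bar v/\kappa$, $b=\Lambda^{-1/2}$, $S(r)=b^{-1}\sin br$, and
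\[
I(\theta)=\int_0^\pi S(r)^{3-\theta}\sin^\theta r\,dr,\qquad
\ell(\theta)=36+20.8\,\theta+44.616\left(\theta-\tfrac23\right)_+ .
\]
We will establish the following three statements:
\begin{gather}
\vol\tilde M\geq2\pi^2\Lambda^{-2}I(\theta),\label{volume}\\
\theta\leq2\quad\text{and}\quad 6+12\bar v+\bar P\geq\ell(\theta),\label{integrand}\\
\ell\, I>8\Lambda^2=307.52\quad\text{on }[0,2].\label{calculus}
\end{gather}
Together they contradict \eqref{GB}.

\medskip
We begin with the volume estimate \eqref{volume}. Write $\sn_k r=\sin(\sqrt k\,r)/\sqrt k$ and fix $0<r<\pi/\sqrt\Lambda$. In a parallel orthonormal frame normal to a unit speed geodesic $\gamma$, the Jacobi operator is $1+E(t)$, where $0\leq E\leq\kappa$ and $\tr E=\Ric(\dot\gamma,\dot\gamma)-3$. For $\tau\in[0,1]$ let $Y_\tau$ and $Z_\tau$ be the matrix solutions of $Y''+(1+\tau E)Y=0$ with
\[
Y_\tau(0)=0,\quad Y_\tau'(0)=1,\qquad Z_\tau(r)=0,\quad Z_\tau'(r)=-1 .
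\]
With Dirichlet conditions on $[0,r]$ we have
\[
-\partial_t^2-1-\tau E\ \geq\ -\partial_t^2-1-\tau\kappa\ >\ 0 .
\]
The first operator has Green's matrix $G_\tau(t,t')=Y_\tau(t)Y_\tau(r)^{-1}Z_\tau(t')^t$ for $t\leq t'$. The second has a scalar Green's function $g_\tau$, independent of $\gamma$. Inversion reverses the operator inequality and the kernels are continuous, so $G_\tau(t,t)\leq g_\tau(t,t)$. Variation of constants gives $\partial_\tau Y_\tau(r)=-\int_0^rZ_\tau^tEY_\tau\,dt$. Hence
\[
\partial_\tau\log\det Y_\tau(r)=-\int_0^r\tr\big(G_\tau(t,t)E(t)\big)\,dt\geq-\int_0^rg_\tau(t,t)\tr E(t)\,dt .
\]
The same identity for the scalar equation says that $\partial_\tau\log\sn_{1+\tau\kappa}r=-\kappa\int_0^rg_\tau(t,t)\,dt$.

Now average over $\dot\gamma(0)$ in the unit tangent bundle of $\tilde M$. The geodesic flow preserves Liouville measure, so $\tr E(t)$ has average $3\bar v=\kappa\theta$ for every $t$. Integrating in $\tau$, we find that the average of $\log\det Y_1(r)$ is at least $(3-\theta)\log\sin r+\theta\log\sn_\Lambda r$. By Klingenberg's theorem the injectivity radius of $\tilde M$ is at least $\pi/\sqrt\Lambda$. Jensen's inequality therefore shows that the balls of this radius have average volume at least
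\[
2\pi^2\int_0^{\pi/\sqrt\Lambda}(\sin r)^{3-\theta}(\sn_\Lambda r)^\theta\,dr=2\pi^2\Lambda^{-2}I(\theta).
\]
This proves \eqref{volume}.

\medskip
To prove \eqref{integrand} we first extract two integral inequalities from the assumption that $M$ is exotic. Let $\lambda$ be the largest eigenvalue of the Weyl operator on $\wedge^2$, and put
\[
\psi=\tfrac12\lambda-v,\qquad\text{so that}\qquad \scal-6\lambda=12(1-\psi).
\]
We will see in \eqref{range} that $\psi\leq\kappa/3$. If the operator $-6\Delta+\scal-6\lambda$ is positive, then $g$ is conformal to a metric of positive isotropic curvature \cite{CZ}. A closed four-manifold with such a metric and finite fundamental group is diffeomorphic to $S^4$ or $\mathbb{RP}^4$ \cite{CTZ}. So there is a function $f\not\equiv0$ with
\begin{equation}\label{ground}
\tfrac12\overline{|\nabla f|^2}+\overline{f^2}\leq\overline{\psi f^2}.
\end{equation}
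As $\Ric\geq3$, the Sobolev inequality of Ilias \cite{Ilias} says that the left side is at least $(\overline{f^4})^{1/2}$. By Cauchy--Schwarz,
\begin{equation}\label{sobolev}
\overline{\psi_+^2}\geq1 .
\end{equation}

Next, the diameter of $M$ is at most $\pi/2$. Otherwise $M$ would be the union of two smooth discs glued along their boundaries \cite{GS}, hence diffeomorphic to $S^4$ by Cerf's theorem \cite{Cerf}. On a closed manifold with $\Ric\geq K$, the first positive eigenvalue of the Laplacian is at least $4s(1-s)\pi^2/\mathrm{diam}^2+sK$ for every $s\in(0,1)$ (see \cite{SZ}, \cite{FLL}). Taking $s=3/5$, this eigenvalue is at least $2\mu$ on $M$, where $\mu=2.82$. So \eqref{ground} and Cauchy--Schwarz give
\[
\overline{(\mu+1-\psi)f^2}\leq\mu(\bar f)^2\leq\mu\,\overline{(\mu+1-\psi)f^2}\cdot\overline{(\mu+1-\psi)^{-1}} .
\]
In other words,
\begin{equation}\label{poincare}
\overline{\phi(\psi)}\geq0,\qquad\text{where}\quad
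\phi(x)=\frac{\mu^2}{\mu+1-x}-\mu=x-1+\frac{(x-1)^2}{3.82-x}.
\end{equation}
The function $\phi$ is increasing and convex for $x<3.82$.

In view of \eqref{sobolev} and \eqref{poincare}, statement \eqref{integrand} follows by averaging the pointwise inequalities
\begin{gather}
P\geq30\psi_+^2,\label{P1}\\
v+\tfrac32\phi(\psi)\leq\tfrac23\kappa,\label{P2}\\
P\geq30+25.74\left(v-\tfrac29\kappa\right)+45.15\,\phi(\psi).\label{P3}
\end{gather}
These hold for every curvature tensor with $1\leq\sec\leq\Lambda$, as we now verify.

Choose the orientation so that $\lambda$ is attained on $\wedge^+$. The largest eigenvalue of $A$ is then $v+\lambda=3v+2\psi$. Using the polar decomposition, identify $\wedge^-$ isometrically with $\wedge^+$ so that $B$ is symmetric and nonnegative. Put
\[
H=\tfrac12(A+C),\qquad D=\tfrac12(A-C),\qquad q=|H|^2-|B|^2,
\]
so that $P=2q+2|D|^2$. For a unit vector $\alpha$ the bivectors $\sigma_\pm=(\alpha,\pm\alpha)/\sqrt2$ represent mutually orthogonal planes. The bounds on their curvatures give
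\begin{equation}\label{order}
0\leq B\leq H,\qquad B\leq\kappa-H .
\end{equation}
Let $m$ and $d$ be the largest eigenvalues of $H$ and $D$, and let $n=3v-m\geq0$ be the sum of the other two eigenvalues of $H$. Since $A=H+D$ and $\tr D=0$,
\begin{equation}\label{d}
d\geq n+2\psi,\qquad d\geq0,\qquad |D|^2\geq\tfrac32d^2 .
\end{equation}
Moreover $\langle D\alpha,\alpha\rangle=\langle R\sigma_+,\sigma_-\rangle$, so Berger's inequality $|R_{1234}|\leq\frac23\kappa$ gives $d\leq\frac23\kappa$. As $m\leq\kappa$, it follows that
\begin{equation}\label{range}
\psi\leq\tfrac13\kappa,\qquad v\leq\tfrac59\kappa-\tfrac23\psi .
\end{equation}
The convex function $\frac59\kappa-\frac23x+\frac32\phi(x)$ is less than $2.7$ at $x=-\frac23\kappa$ and less than $3.3$ at $x=\frac13\kappa$. Since $3.3<\frac23\kappa$, this proves \eqref{P2} for $\psi\geq-\frac23\kappa$. For smaller $\psi$ we have $v+\frac32\phi(\psi)\leq\kappa+\frac32\phi(-\frac23\kappa)<2.7$.

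Thorpe's trick (see \cite[Section 2]{BKM}) states that $\sec\geq1$ if and only if $R-\mathrm{Id}+t\,{*}\geq0$ for some $t\in\mathbb R$. For such a $t$ the two conjugate matrices
\[
\begin{pmatrix}A+t&B\\B&C-t\end{pmatrix},\qquad
\begin{pmatrix}C-t&-B\\-B&A+t\end{pmatrix}
\]
are nonnegative. Hence so is the trace of their product, which equals $2(q-|D|^2-3t^2)$. The two smallest eigenvalues of $A$ add up to $-2\psi$, so $t\geq\psi$. Thus
\begin{equation}\label{thorpe}
q\geq|D|^2+3\psi_+^2 .
\end{equation}
With \eqref{d} this gives $P\geq6d^2+6\psi_+^2\geq30\psi_+^2$, which is \eqref{P1}.

For \eqref{P3} we also need lower bounds for $q$ that come from the upper curvature bound. We claim that
\begin{equation}\label{e}
e:=6\kappa v-\kappa^2-q\ \leq\ \min\left\{\tfrac52\kappa n,\ \ 2\kappa n+\tfrac18\kappa^2,\ \ 2\kappa^2\right\}.
\end{equation}
Note that $e=2\kappa n+\kappa(2m-\kappa)-q$, and recall that $0\leq X\leq Y$ implies $|X|\leq|Y|$. In an eigenbasis of $H$ write
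\[
H=\begin{pmatrix}m&0\\0&H'\end{pmatrix},\qquad B=\begin{pmatrix}\beta&u^t\\u&B'\end{pmatrix}.
\]
By \eqref{order} we have $0\leq\beta\leq\kappa-m$ and $|B'|\leq|H'|$, as well as
\[
|u|^2\leq\beta\tr B',\qquad |u|^2\leq(m-\beta)(n-\tr B').
\]
Multiplying the last two inequalities yields $|u|^2\leq mn/4\leq\kappa n/4$. Therefore $q\geq m^2-\beta^2-2|u|^2\geq\kappa(2m-\kappa)-\frac12\kappa n$, which is the first bound in \eqref{e}. The second follows from
\[
q\geq\tr\big((H-B)H\big)\geq m(m-\beta)\geq m(2m-\kappa)\geq\kappa(2m-\kappa)-\tfrac18\kappa^2 .
\]
The third is the inequality $|B|^2\leq|\kappa-H|^2$.

Now write $P=0.825\,q+1.175\,q+2|D|^2$. In the first term substitute $q=6\kappa(v-\frac29\kappa)+\frac13\kappa^2-e$ and use $\frac13\kappa^2>9$. To the other terms apply \eqref{thorpe} and \eqref{d}. The result is
\[
P\geq25.74\left(v-\tfrac29\kappa\right)+7.425+Q,\qquad Q=4.7625\,d^2+3.525\,\psi_+^2-0.825\,e .
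\]
So \eqref{P3} reduces to
\[
Q\geq F(\psi):=22.575\,\big(1+2\phi(\psi)\big).
\]
There are three cases, one for each bound in \eqref{e}.

If $\psi\geq0$, we use $e\leq13n$ and $d\geq n+2\psi$ to get
\[
Q-F(\psi)\geq22.575\Big(1-\frac2{3.82-\psi}\Big)(1-\psi)^2+4.7625\,n^2-(10.725-19.05\,\psi)\,n .
\]
For $\psi\geq1$ every term is nonnegative, because $\psi\leq\kappa/3<1.82$. For $0\leq\psi\leq1$ the right side is at least $6.5(1-\psi)^2-10.725(1-\psi)n+4.7625\,n^2$, which is a positive definite quadratic form in $1-\psi$ and $n$.

If $-2.2\leq\psi\leq0$, we use $e\leq10.4\,n+3.38$ and $n\leq d-2\psi$ to get
\[
Q\geq4.7625\,d^2-8.58\,d+17.16\,\psi-2.7885\geq17.16\,\psi-6.7 .
\]
This affine function dominates the convex function $F$ on $[-2.2,0]$, since $F(0)<-10$ and $F(-2.2)<-45$.

If $\psi\leq-2.2$, we use $e\leq54.08$ to get $Q\geq-44.616>F(-2.2)\geq F(\psi)$. This finishes the proof of \eqref{P3}, and hence of \eqref{integrand}.

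\medskip
It remains to check the one-variable inequality \eqref{calculus}. We show that $1/I$ is convex. Since $\ell$ is affine on $[0,\frac23]$ and on $[\frac23,2]$, it will then suffice to treat $\theta=0,\frac23,2$.

The function $L=\log(S(r)/\sin r)$ increases from $0$ to $\infty$ on $(0,\pi)$. Put $w=L'>0$, $a=S'/S>0$, $y=aw$ and $\eta=1-b^2=26/31$. Then
\[
a'=-b^2-a^2,\qquad w'=\sin^{-2}r-S^{-2}=\eta-2y+w^2>0,
\]
and so $y'=a(\eta-3y)+w(y-b^2)$. We have $y\to\eta/3$ as $r\to0$, and $y'>0$ whenever $y=0.3\,\eta$. Thus $y>0.3\,\eta$ throughout. Changing variables,
\[
I(\theta)=\int_0^\infty \exp(-\theta L)\,\rho\,dL,\qquad \rho=\frac{S^3}w,\qquad
\frac{d\log\rho}{dL}=\frac{5a}w-\frac\eta{w^2}-1 .
\]
The $r$-derivative of the last expression, multiplied by $w^3$, is
\[
5a'w^2-(5y-2\eta)w'=w^2(2\eta-5y-5b^2)+(5y^2-9\eta y+2\eta^2).
\]
The left side is negative if $y\geq0.4\,\eta$, and both terms on the right are negative if $0.3\,\eta\leq y\leq0.4\,\eta$. So $\exp(-\theta L)\rho/I(\theta)$ is a log-concave probability density on $(0,\infty)$. Its tail function $T$ is then log-concave with $T(0)=1$, so $T(s+t)\leq T(s)T(t)$. Integrating over $s,t>0$ shows that the second moment is at most twice the square of the first. This says $II''\leq2(I')^2$, that is, $1/I$ is convex.

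With $c=\cos\pi b=0.30420\ldots$, direct integration gives
\[
I(0)=\Lambda^2\left(\tfrac23-c+\tfrac13c^3\right)>14,\qquad I(2)=\frac{2(1-c)}{b^2(4-b^2)}>2.247 .
\]
For $I(\frac23)$ put $r=\pi t$, and let $\langle\cdot\rangle$ denote the mean with respect to the probability density $p(t)=20t^3(1-t)$ on $[0,1]$. Jensen's inequality gives
\[
\log I(\tfrac23)\geq\log\pi+\tfrac73\langle\log S(\pi t)\rangle+\tfrac23\langle\log\sin\pi t\rangle-\langle\log p\rangle .
\]
The means of $\log t$, $\log(1-t)$, $t^2$ and $t^4$ are $-\frac9{20}$, $-\frac{77}{60}$, $\frac{10}{21}$ and $\frac5{18}$. In particular $\langle\log p\rangle<0.363$. The expansion $\log\sin\pi t=-\log2-\sum_{k\geq1}k^{-1}\cos2\pi kt$ gives
\[
\langle\log\sin\pi t\rangle=-\log2+\frac{5\zeta(3)}{\pi^2}-\frac{30\zeta(5)}{\pi^4}>-0.404 .
\]
For $z^2\leq1.6$ we have $\log(z/\sin z)\leq z^2/6+z^4/150$: the left side is $z^2/6$ plus higher even powers with positive coefficients, so it is enough to check $z^2=1.6$. As $\pi^2b^2<1.6$,
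\[
\langle\log S(\pi t)\rangle\geq\log\pi-\frac9{20}-\frac{1.6}6\cdot\frac{10}{21}-\frac{2.56}{150}\cdot\frac5{18}>0.5629 .
\]
Adding up, $\log I(\frac23)>1.825$, and so $I(\frac23)>6.2$.

Since $\ell(0)=36$, $\ell(\frac23)>49.8$ and $\ell(2)=137.088$, the product $\ell I$ exceeds $308$ at all three points. This establishes \eqref{calculus}, and with it Theorem \ref{main}.

\end{document}
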